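\documentclass[a4paper,12pt]{article}

\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lmm}{Lemma}

\numberwithin{equation}{section}

\newcommand{\pr}{\par\noindent{\bf [Proof]}\quad}
\newcommand{\prend}{\hfill$\square$\par\medskip}
\newcommand{\1}{{\bf 1}}
\newcommand{\wt}{{\rm wt}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\sech}{\operatorname{sech}}
\newcommand{\CE}{{\cal E}}
\newcommand{\CX}{{\cal X}}
\newcommand{\bC}{{\mathbb C}}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\bN}{{\mathbb N}}
\newcommand{\bR}{{\mathbb R}}

\begin{document}
\title{Rationality and $C_2$-cofiniteness of holomorphic and unitary vertex operator algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
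\maketitle

\begin{abstract}
We prove that every simple holomorphic vertex operator algebra is rational, and that it is $C_2$-cofinite if it is unitary. More generally, a simple unitary vertex operator algebra is $C_2$-cofinite if and only if it has at most countably many simple $\bN$-gradable modules. In particular, Zhu's conjecture that rationality implies $C_2$-cofiniteness holds in the unitary case.
\end{abstract}

\section{Introduction}
A simple vertex operator algebra (VOA) $V$ is called holomorphic if every simple $\bN$-gradable $V$-module is isomorphic to $V$. The classification results for holomorphic VOAs of central charge at most $24$ (see \cite{DM} and \cite{EMS}) rest on two further hypotheses. One is rationality, that is, complete reducibility of $\bN$-gradable modules. The other is $C_2$-cofiniteness, that is, $\dim V/C_2(V)<\infty$, where $C_2(V)$ is spanned by the vectors $a(-2)b$. Miyamoto \cite{M1} asked whether these hypotheses are needed when $V$ is unitary. He removed the first one, by proving that a unitary simple holomorphic VOA of CFT-type is rational. We remove the second one, and we show that rationality needs neither unitarity nor the CFT-type condition.

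\begin{thm}\label{Hol}
Let $V$ be a simple holomorphic VOA.\\
{\rm (1)} $V$ is rational.\\
{\rm (2)} If $V$ is unitary, then $V$ is $C_2$-cofinite and every weak $V$-module is a direct sum of copies of $V$.
\end{thm}

Hence the classification results above apply to all unitary simple holomorphic VOAs. Part (2) comes from the next theorem, in which $V$ need not be holomorphic. We write $[\omega]$ for the image of the conformal vector in the Zhu algebra $A(V)$.

\begin{thm}\label{Uni}
For a simple unitary VOA $V$, the following are equivalent.\\
{\rm (a)} $V$ is $C_2$-cofinite.\\
{\rm (b)} $\dim A(V)<\infty$.\\
{\rm (c)} $V$ has at most countably many inequivalent simple $\bN$-gradable modules.\\
{\rm (d)} $[\omega]$ is algebraic over $\bC$.\\
In particular, every simple unitary rational VOA is $C_2$-cofinite and regular.
\end{thm}

Here regular means that all weak modules are direct sums of simple ordinary modules. The last assertion is the unitary case of a conjecture which goes back to Zhu \cite{Z}. Sun and Yang \cite{SY} recently proved the conjecture for two classes of VOAs generated in weight one or two. Miyamoto \cite{M2} proved $C_2$-cofiniteness for VOAs of moonshine type. Dong, Jiao and Xu \cite{DJX}, expanding an argument of Huang, proved it for unitary VOAs in which $\omega$ is a positive combination of conformal vectors of suitable regular subalgebras. As in \cite{DJX}, we bound the weights of vectors orthogonal to $C_2(V)$, but we have no such subalgebras at hand.

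Our proof uses trace functions, whose convergence is usually deduced from $C_2$-cofiniteness. So we first show in \S 2 that {\it every} simple unitary VOA has polynomial energy bounds in the sense of \cite{CKLW} and a convergent character. Such energy bounds were known for strongly rational unitary VOAs \cite{O} and for unitary VOAs which generate a conformal net \cite[Theorem 5.10]{I}; see also \cite{CT}. Convergence of the character was known for conformal nets \cite{HT2}. Our main tool is the quantum energy inequality of Fewster and Hollands \cite{FH}, which Henriques and Tener \cite{HT1} used in a similar way to bound the operators attached to annuli.

Theorem \ref{Uni} is proved in \S 3 and Theorem \ref{Hol} in \S 4. We do not settle Zhu's conjecture for non-unitary VOAs, even holomorphic ones.

\section{Preliminaries and two propositions on growth}
A VOA $(V,Y,\1,\omega)$ is defined over $\bC$ and has a grading $V=\bigoplus_{n\in\bZ}V_n$ with $\dim V_n<\infty$ and $V_n=0$ for $n\ll0$. Its central charge is $c$. We write $Y(v,z)=\sum v(n)z^{-n-1}$ and $o_k(v)=v(\wt(v)-1+k)$, extended linearly. Thus $o_k(v)$ lowers weights by $k$. We use the standard properties of vertex operators in \cite{LL} freely. The first lemma is the well-known resolvent argument of Amitsur and Dixmier.

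\begin{lmm}\label{alg}
If a VOA $V$ has at most countably many inequivalent simple $\bN$-gradable modules, then $[\omega]$ is algebraic.
\end{lmm}

\pr
The element $[\omega]$ is central. If $[\omega]-\lambda$ is not invertible, then it annihilates a simple $A(V)$-module, and by \cite{Z} there is a simple $\bN$-gradable module of lowest weight $\lambda$. So $[\omega]-\lambda$ is invertible for uncountably many $\lambda\in\bC$. As $A(V)$ has countable dimension, the inverses are linearly dependent. Clearing denominators, we get a nonzero polynomial which vanishes at $[\omega]$.
\prend

From here to the end of \S 3, $V$ is simple and unitary \cite{DL,CKLW}. So $V$ has an anti-linear involution $\phi$ and a positive definite Hermitian form with $(\1,\1)=1$ and
$$(Y(e^{zL(1)}(-z^{-2})^{L(0)}a,z^{-1})u,v)=(u,Y(\phi(a),z)v).$$
Then $V$ is of CFT-type, $\phi$ is anti-unitary, and $o_k(a)^*=(-1)^{\wt(a)}o_{-k}(\phi(a))$ if $a$ is homogeneous and $L(1)a=0$. Let $P_h$ be the space of primary vectors of weight $h$. We call $a\in P_h$ Hermitian if $\phi(a)=(-1)^ha$. The space $P_h$ has an orthonormal basis of Hermitian vectors. Moreover $V$ is the orthogonal sum of the Virasoro submodules $V^{[h]}$ generated by the $P_h$, and $V^{[h]}$ is a finite sum of irreducible ones.

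Let $\Pi_n$ and $\Pi_{\le N}$ be the projections onto $V_n$ and $V_{\le N}=\bigoplus_{n\le N}V_n$. A vector $\psi$ of the Hilbert space completion is smooth if $\|\Pi_n\psi\|$ decreases faster than any power of $n$. For such vectors we have, by \cite{GW},
\begin{equation}\label{lin}
\|L(k)\psi\|\le C(1+|k|)^{3/2}\|(1+L(0))\psi\|.
\end{equation}
The letter $C$ denotes constants which may change from line to line.

We write $\langle g\rangle$ for the mean of a function $g$ on $\bR/2\pi\bZ$. For a smooth function $f=\sum f_ke^{ik\theta}\ge0$ with finitely many zeros, set
$$T(f)=\sum_kf_kL(k),\qquad I(f)=\frac{c}{24}\langle (f')^2/f\rangle,\qquad \mu(f)=\langle 1/f\rangle^{-1}\ge 0.$$
We need the inequality of \cite{FH} in a form which keeps track of the lowest weight.

\begin{lmm}\label{QEI}
If $\psi$ is a smooth vector in the closure of $V^{[h]}$, then
$$(T(f)\psi,\psi)\ge(\mu(f)h-I(f))\|\psi\|^2.$$
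In particular, $T(f)\ge -I(f)$ on all smooth vectors.
\end{lmm}

\pr
Passing to $f+\epsilon$, we may assume $f>0$. The closure of $V^{[h]}$ carries a projective unitary representation $U$ of the orientation preserving diffeomorphisms of the circle. It preserves smooth vectors, and $\hat T(f)=T(f)-\frac{c}{24}\langle f\rangle$ satisfies
$$U(\gamma)\hat T(f)U(\gamma)^{-1}=\hat T((\gamma'f)\circ\gamma^{-1})-\frac{c}{12}\langle f\{\gamma,\theta\}\rangle,$$
where $\{\gamma,\theta\}$ is the Schwarzian derivative (see \cite{GW} and \cite[\S 3]{FH}). Choose $\gamma$ with $\gamma'=\mu(f)/f$. Then $f\{\gamma,\theta\}=-f''+(f')^2/2f$, and so
$$U(\gamma)T(f)U(\gamma)^{-1}=\mu(f)L(0)+\frac{c}{24}(\langle f\rangle-\mu(f))-I(f).$$
Since $L(0)\ge h$ and $\langle f\rangle\ge\mu(f)$, the lemma follows.
\prend

Let $p(z)=\sum_{k\ge0}p_kz^k\ne0$ have real coefficients and be holomorphic near the closed unit disc, and assume $f(\theta)=\re p(e^{i\theta})\ge0$. Put $D=\sum p_kL(k)$ and $\eta(z)=zp(z)$. Then $\eta>0$ on $(0,1)$ and $\re(D\psi,\psi)=(T(f)\psi,\psi)$. Hence, for a differentiable family of smooth vectors $\psi(z)$, $0<z<1$,
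\begin{equation}\label{flow}
\eta\psi'=D\psi\quad\Longrightarrow\quad \frac{d}{dz}\|\psi\|^2\ge-\frac{2I(f)}{\eta(z)}\|\psi\|^2 .
\end{equation}
For $v\in V$, set $\|v\|_N=\|\Pi_{\le N}Y(v,1)\Pi_{\le N}\|$, where $Y(v,1)=\sum_ko_k(v)$.

\begin{prop}\label{energy}
Let $V$ be a simple unitary VOA. For each $v\in V$ there is $k$ such that $\|v\|_N\le N^k$ for all $N\ge2$.
\end{prop}

\pr
Let $a\in P_h$ be Hermitian with $h\ge1$. Constants $C$ may depend on $a$, but not on $N$. For $X\in V$ and large $n$, $\|o_{-n}(a)X\|^2=([o_n(a),o_{-n}(a)]X,X)$ is a polynomial in $n$. So $Y(a,z)X$ is smooth for $0<z<1$. Let $B(z)$ be the norm of the restriction of $Y(a,z)$ to $V_{\le N}$. Put $\rho=N^{-4}$, $z_0=1-\rho$ and $B_0=B(z_0)$. Since $Y(a,z)=z^{L(0)-h}Y(a,1)z^{-L(0)}$, we have $\|a\|_N\le CB_0$.

We first compare $B_0$ with $B(z)$ for $z$ closer to $1$. Take
$$p(z)=\frac{\rho(1-z)}{1+\rho-z},\qquad
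f=\frac{\rho(1+\rho/2)\sigma^2}{(1+\rho)\sigma^2+\rho^2},\qquad \sigma=2\sin(\theta/2).$$
Then $(f')^2/f\le 6\rho^5(\sigma^2+\rho^2)^{-3}$, whose mean is bounded independently of $\rho$. Also $|p_k|\le\rho$, so the norm of $D$ on $V_{\le N}$ is bounded by (\ref{lin}). Thus
$$I(f)+\|D|_{V_{\le N}}\|\le\kappa$$
with a constant $\kappa$ {\it independent of $N$ and $a$}. Let $X(z)\in V_{\le N}$ solve $\eta X'=DX$, with an arbitrary initial value $X(z_0)$. As $a$ is primary, $[D,Y(a,z)]=(\eta\partial_z+h\eta')Y(a,z)$. Hence (\ref{flow}) applies to $\psi=\eta^hY(a,z)X(z)$, and we get
$$\eta(z_0)^hB_0\le\exp\Big(\kappa\int_{z_0}^z\frac{d\zeta}{\eta(\zeta)}\Big)\eta(z)^hB(z)\qquad(z_0\le z<1).$$
Write $z=1-y$. The integral is at most $2\log(\rho/y)+2$, while $\eta(z_0)\ge\rho/4$ and $\eta(z)\le y$. Therefore
\begin{equation}\label{doubling}
\rho^{2h}B_0^2\le Cy^{2h-4\kappa}B(1-y)^2\qquad(0<y\le\rho).
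\end{equation}

We next estimate the right side. Fix an integer $K\ge4\kappa$ and a basis of $V_{\le K}$ containing $\1$, and let $\nu_N\ge1$ be the maximum of $\|b\|_N$ over this basis. For a homogeneous unit vector $X\in V_{\le N}$ and $x=z^2$, put
$$Q(x)=(1-x)^{2h}\|Y(a,z)X\|^2=(1-x)^{2h}\sum_{n\ge-N}\|o_{-n}(a)X\|^2x^{n-h}.$$
This equals $(1-x)^{2h}(Y(a,1)Y(a,x)X,X)$. By locality, $Q$ is a Laurent polynomial with $Q(1/x)=Q(x)$. So its exponents lie in $[-N-h,N+h]$, and its coefficients involve only $n\le N+2h$. For these $n$ we have $\|o_{-n}(a)X\|^2\le z_0^{2h-2n}B_0^2\le CB_0^2$. Hence $|Q^{(K+1)}|\le CN^{K+2}B_0^2$ on $[z_0^2,1]$. On the other hand, associativity gives
$$Q(x)=\sum_{m\ge0}(1-x)^mx^{-m}\big(o_0(a(2h-1-m)a)X,X\big)$$
near $x=1$, and $a(2h-1-m)a\in V_m$. So the derivatives of $Q$ at $1$ of order at most $K$ are bounded by $C\nu_N$. We apply Taylor's formula. Since $y\le1-x\le2y$ and a vector of $V_{\le N}$ has at most $N+1$ homogeneous components, (\ref{doubling}) becomes
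$$\rho^{2h}B_0^2\le CNy^{-4\kappa}\big(\nu_N+N^{K+2}B_0^2\,y^{K+1}\big).$$
Choose $y=\rho^{2h}N^{-K-4}$. The second term on the right is then at most $CN^{-1}\rho^{2h}B_0^2$, and for large $N$ it is absorbed by the left side. We obtain
\begin{equation}\label{root}
\|a\|_N\le N^C\nu_N^{1/2}\qquad\mbox{for large }N.
\end{equation}

For homogeneous $v$ and $j\ge1$ we have $\|L(-j)v\|_N\le N^C\|v\|_N$. For $j=1$ this follows from $o_k(L(-1)v)=-(k+\wt(v))o_k(v)$. For $j\ge2$, $Y(L(-j)v,1)$ is a sum of terms $L(k)Y(v,1)$ with $k\le-2$ and $Y(v,1)L(k)$ with $k\ge-1$, with coefficients polynomial in $k$. After $L(-1)$ is moved to the left, all intermediate weights in a matrix element on $V_{\le N}$ are at most $N$, and (\ref{lin}) gives the claim. Since $V$ is spanned by Virasoro descendants of Hermitian primary vectors, every $v\in V$ satisfies a bound of the form (\ref{root}). Applying this to the basis of $V_{\le K}$, we get $\nu_N\le N^C\nu_N^{1/2}$. So $\nu_N$ grows polynomially, and hence so does every $\|v\|_N$.
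\prend

\begin{prop}\label{growth}
If $V$ is a simple unitary VOA, then $\dim V_n\le\exp(Cn^{4/5})$ for all $n$.
\end{prop}

\pr
The number of partitions of $n$ is at most $e^{C\sqrt n}$, so it is enough to bound $d=\dim P_n$. Assume $n\ge2$ and $d\ge1$, and let $e_1,\dots,e_d$ be a Hermitian orthonormal basis of $P_n$. The series $(z_1-z_2)^{2n}\sum_iY(e_i,z_1)Y(e_i,z_2)\1$ lies in $V[[z_1,z_2]]$. So we can define, weight by weight,
$$\Psi(z)=\sum_iY(e_i,z)Y(e_i,-z)\1\qquad(0<z<1).$$
The inner product of that series with itself is the Taylor series of a rational function with poles only at $z_i\bar z_j=1$. Hence $\Psi(z)$ is smooth, and $z^{4n}\|\Psi(z)\|^2$ is the value at $(1/z,z,-z,-1/z)$ of the rational function
$$\sum_{i,j}(Y(e_j,x_1)Y(e_i,x_2)Y(e_i,x_3)Y(e_j,x_4)\1,\1)
=(x_{12}x_{34})^{-2n}H\Big(\frac{x_{12}x_{34}}{x_{13}x_{24}}\Big).$$
Here $x_{ij}=x_i-x_j$, and the form of the right side is due to M\"obius covariance. Evaluation at $(\infty,1,x,0)$ shows that $H(x)=\sum_{m\ge0}H_mx^m$ for $|x|<1$, where $H_m=\sum_{i,j}\|\Pi_mY(e_i,1)e_j\|^2\ge0$. Thus
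$$\|\Psi(z)\|^2=(1-z^2)^{-4n}H(x),\qquad x=\Big(\frac{1-z^2}{1+z^2}\Big)^2,\qquad (\Psi(z),\1)=d(2z)^{-2n}.$$
For $b\in V_m$, skew symmetry gives $(Y(e_i,1)e_j,b)=(e_j,Y(e_i,1)b)=\pm(e_j,o_0(b)e_i)$. So $H_m\le d\,n^{C_m}$ by Proposition \ref{energy}, with $C_m$ independent of $n$.

For even $k\ge0$ we have $L(k)\Psi=(z^{k+1}\partial_z+2n(k+1)z^k)\Psi$. Hence (\ref{flow}) applies to $\psi=\eta^{2n}\Psi$ whenever $p$ is even. We use it twice.

First let $p=1-z^2$. Then $I(f)=c/6$ and $\|\psi\|^2=z^{4n}H(x)$. Since $x'/x=-8z/(1-z^4)$, (\ref{flow}) reads
$$\frac{xH'(x)}{H(x)}\le\frac{1+z^2}{8z^2}\Big(4n(1-z^2)+\frac c3\Big).$$
Let $z_*=(1-1/n)^{1/2}$ and let $x_*$ be the corresponding value of $x$. At $z_*$ the right side is at most $K=3/2+c/8$. Since $H_m\ge0$, Markov's inequality gives
$$H(x_*)\le2\sum_{m\le2K}H_mx_*^m\le d\,n^C.$$

Next let $p=(1-z^2)/(1+\beta z^2)$, where $\beta=1-\delta$ and $\delta=n^{-1/4}$. Then $f=2\delta\sin^2\theta\,|1+\beta e^{2i\theta}|^{-2}$, so $|(\sqrt f)'|\le C\delta^{-3/2}$ and $I(f)\le C\delta^{-3}$. Integrating (\ref{flow}) from $1/n$ to $z_*$, we get
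$$p(1/n)^{2n}4^{-n}d\le\|\psi(1/n)\|\le n^{C\delta^{-3}}\|\psi(z_*)\|\le n^{C\delta^{-3}}(1+\beta z_*^2)^{-2n}H(x_*)^{1/2}.$$
Here $p(1/n)^{2n}\ge1/16$ and $1+\beta z_*^2\ge2-\delta-1/n$. Therefore
$\log d\le C(n\delta+\delta^{-3}\log n)\le Cn^{4/5}$.
\prend

\section{Proof of Theorem \ref{Uni}}
The main step is the following.

\begin{prop}\label{key}
Let $V$ be a simple unitary VOA such that $[\omega]$ is algebraic. Then $C_2(V)+L(-2)V$ has finite codimension in $V$.
\end{prop}

The subspace $C_2(V)+L(-2)V$ is graded and $\phi$-invariant, and it contains $L(-k)V$ for all $k\ge1$. Suppose that it does not contain $V_N$, where $N\ge1$. Then there is a nonzero Hermitian $w\in P_N$ orthogonal to it. Our task is to bound $N$. {\it In this section, constants are independent of $w$ and $N$ unless they carry the subscript $w$.} For homogeneous $a\in V$ we have
\begin{equation}\label{perp}
o_k(a)w=0\qquad\mbox{for }k>\wt(a).
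\end{equation}
Indeed, if $L(1)a=0$, then $o_k(a)^*$ maps $V$ into $C_2(V)$. The general case follows because $o_k(L(-1)a)$ is a multiple of $o_k(a)$.

We regard $W=Y(w,1)$ as a Hermitian matrix with blocks $\Pi_mW\Pi_n$. For $t>0$, put
$$\xi=e^{-tL(0)/2}We^{-tL(0)/2},\qquad F(t)=\tr\xi^2=\sum_{m,n}\|\Pi_mW\Pi_n\|_2^2\,e^{-t(m+n)},$$
where $\|\cdot\|_2$, applied to an operator, is the Hilbert--Schmidt norm. By Propositions \ref{energy} and \ref{growth}, the series converges and $\log F(t)\le C_wt^{-4}$ for $t\le1$. These propositions also give absolute and locally uniform convergence of all the traces below, since each intermediate weight is damped exponentially. As $\log F$ is convex, the function $E(t)=-F'(t)/F(t)>0$ is non-increasing, and
\begin{equation}\label{apriori}
E(t)\le\frac2t\log\frac{F(t/2)}{F(t)}\le C_wt^{-5}\qquad(t\le1).
\end{equation}
We will estimate $E(t)-2N/t$ from below by unitarity and from above by the Zhu algebra.

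\begin{lmm}\label{lower}
For all $t>0$, we have $\displaystyle E(t)-\frac{2N}{t}\ge\frac{N}{12}-\frac{\pi^2c}{12t^2}$.
\end{lmm}

\pr
If $a\in P_h$, $b\in P_{h'}$ and $h+h'<N$, then $(Wb,a)=\pm(o_{N-h}(b)w,a)=0$ by skew symmetry and (\ref{perp}). Since $w$ is primary,
\begin{equation}\label{ward}
[L(k),W]=[L(0),W]+NkW.
\end{equation}
By induction on the weights, $(Wb,a)=0$ for all $a\in V^{[h]}$ and $b\in V^{[h']}$. So the block $\xi^{h,h'}$ of $\xi$ between these two subspaces vanishes for $h+h'<N$. Moreover $\|\xi^{h,h'}\|_2=\|\xi^{h',h}\|_2$. If $\mu(f)=1$, Lemma \ref{QEI} therefore gives
\begin{equation}\label{trQEI}
2\tr(\xi T(f)\xi)\ge\sum_{h,h'}(h+h'-2I(f))\|\xi^{h,h'}\|_2^2\ge(N-2I(f))F.
\end{equation}

We compute the left side. Clearly $2\tr(\xi L(0)\xi)=EF$. For $k\ne0$, let $q=e^{-t}$ and $X_k=\tr(q^{L(0)}L(k)Wq^{L(0)}W)$. Move $L(k)$ past $Wq^{L(0)}$ by (\ref{ward}). The term with $[L(0),W]$ vanishes by the symmetry in $m$ and $n$, so $X_k=NkF+q^kX_k$. Hence $2\tr(\xi L(k)\xi)=2q^{k/2}X_k=NkF/\sinh(kt/2)$, and
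$$2\tr(\xi T(f)\xi)/F=\langle f\rangle(E-2N/t)+N\langle f\Gamma\rangle,$$
where, by Poisson summation,
$$\Gamma(\theta)=\frac2t+\sum_{k\ne0}\frac{ke^{ik\theta}}{\sinh(kt/2)}=\frac{2\pi^2}{t^2}\sum_{j\in\bZ}\sech^2\frac{\pi(\theta+2\pi j)}{t}.$$
Now put
$$g(\theta)=\frac{\sqrt2\,\pi}{t}\sum_{j\in\bZ}\sech\frac{\pi(\theta+2\pi j)}{t},\qquad \epsilon=1-\frac1{\sqrt2},\qquad f=\frac{1}{g+\epsilon}.$$
Then $\Gamma\le g^2$, $\langle g\rangle=1-\epsilon$ and $|g'|\le\pi g/t$. It follows that $\mu(f)=1$, $\langle f\Gamma\rangle\le1-\epsilon$ and $2I(f)\le\pi^2c\langle f\rangle/12t^2$. So (\ref{trQEI}) yields
$$\langle f\rangle\Big(E-\frac{2N}{t}+\frac{\pi^2c}{12t^2}\Big)\ge\epsilon N.$$
Since $\langle f\rangle\le1/\epsilon$ and $\epsilon^2>1/12$, we are done.
\prend

For the upper bound we pass to the cylinder. By \cite[\S 4.2]{Z}, the operators $Y[a,x]=Y(e^{xL(0)}a,e^x-1)$ define a VOA structure on $V$ with conformal vector $\omega-\frac c{24}\1$, and there is an isomorphism $\iota$ from the original VOA onto it. Put
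$$\CX(v,x)=\sum_ko_k(\iota v)e^{-kx}.$$
Then $\CX(\omega,x)=\sum L(k)e^{-kx}-c/24$, and associativity takes the form $\CX(a,x+x')\CX(b,x')=\CX(Y(a,x)b,x')$. Define
$$S(v)=\tr(\xi\,\CX(v,\pi i)\,\xi),\qquad S(a,b;x)=\tr(\xi\,\CX(a,x+\pi i)\CX(b,\pi i)\,\xi),$$
the latter for $0<\re x<t/2$. Set $\CE=E(t/2)+2/t$.

\begin{lmm}\label{elliptic}
Let $a,b\in V$ and $0<t\le1$.\\
{\rm (1)} $S(a,b;x)$ extends to an elliptic function with periods $2t$ and $2\pi i$, with poles at most at $0$ and $\pm t/2+\pi i$ modulo periods. Its Laurent series at $0$ is $S(Y(a,x)b)$. If $a=\omega$, its Laurent coefficient of order $-2$ at $\pm t/2+\pi i$ is $NS(b)$.\\
{\rm (2)} There are $C$ and $k$, depending only on $a$ and $b$, such that $|S(a,b;x)|\le C\CE^kF(t)$ for $\im x=\pm\pi/2$.
\end{lmm}

\pr
Write $A(x)=\CX(a,x+\pi i)$ and $B=\CX(b,\pi i)$. By locality there is $l$ such that
$$(1-e^{-x})^l[A(x),B]=0,\qquad(1+e^{-x})^l[A(x),W]=0$$
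as formal series in $e^x$. By (\ref{perp}), we can choose $l$ independent of $w$. Put $M(x)=(1-e^{-x})^lA(x)B$. Comparing the two orders of the product, we see that $\Pi_mM(x)\Pi_n$ is a Laurent polynomial in $e^x$ with exponents in $[-n-l,m]$. Only intermediate weights up to $m+n+l$ contribute to it. So Proposition \ref{energy} gives
\begin{equation}\label{block}
\|\Pi_mM(x)\Pi_n\|\le C(1+m+n)^j\max(e^{m\re x},e^{-(n+l)\re x})
\end{equation}
for some $j$. The same holds for $(1+e^{-x})^lA(x)W$, with constants depending on $w$.

Consider the four traces
$$\tr(\xi A(x)B\xi),\quad \tr(A(x-t)\xi B\xi),\quad \tr(\xi BA(x-2t)\xi),\quad \tr(\xi A(x-2t)B\xi).$$
They converge for $\re x$ in $(0,\frac t2)$, $(\frac t2,\frac{3t}2)$, $(\frac{3t}2,2t)$ and $(2t,\frac{5t}2)$, respectively. We have $e^{-rL(0)}A(x)=A(x-r)e^{-rL(0)}$. So, up to cyclic permutation, consecutive traces differ by interchanging $A(x-\frac t2)$ with $W$, then $A(x-\frac{3t}2)$ with $W$, and then $A(x-2t)$ with $B$. By (\ref{block}) and its analogue for $W$, after multiplication by the relevant factor of
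$$\Theta(x)=\big((1-e^{-x})(1+e^{t/2-x})(1+e^{3t/2-x})(1-e^{2t-x})\big)^l,$$
two consecutive traces are given by one series, which converges uniformly near the line between their strips. This proves the continuation and the periodicity. It also shows that Laurent coefficients can be computed block by block, and (1) follows from associativity and $w\in P_N$.

Since $1/\CE\le t/2$ and $E(t/2)\le\CE$, we have
$$\sum_{m,n}\|\Pi_m\xi\Pi_n\|_2^2\,e^{(m+n)/\CE}=F(t-1/\CE)\le eF(t).$$
By the Cauchy--Schwarz inequality, $\sum(1+m+n)^j\|\Pi_m\xi\Pi_n\|_2\le C\CE^{j+1}F(t)^{1/2}$. Together with (\ref{block}), this gives $|\tr(\xi M(x)\xi)|\le C\CE^{2j+2}F(t)$ for $\re x=0$. The function $\Theta(x)S(a,b;x)$ is holomorphic and $2\pi i$-periodic on $0\le\re x\le2t$, and we have just bounded it by $C\CE^{2j+2}F(t)$ on both boundary lines. As $|\Theta(x)|\ge1$ for $\im x=\pm\pi/2$, the maximum principle gives (2).
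\prend

From now on we put $s=\pi^2/t$ and $\hat E(s)=E(\pi^2/s)$, a non-decreasing function of $s$. The next proof adapts Zhu's derivation of differential equations for trace functions \cite{Z}. The equation holds only up to a small error, but it uses $A(V)$ in place of $V/C_2(V)$.

\begin{lmm}\label{upper}
Assume that $[\omega]$ is algebraic. There is a constant $C_0$ with the following property. If $s_0\ge C_0$ and $\hat E(4s_0)\le e^{s_0/C_0}$, then
$$\hat E(s)-2Ns/\pi^2\le C_0s^2\qquad\mbox{for some }s\in[s_0,s_0+2].$$
\end{lmm}

\pr
By the substitution $z=e^y-1$ in Zhu's definitions, $\iota$ identifies $A(V)$ with $V/O$. Here $O$ is spanned by the vectors $\Res_y\frac{e^y}{(e^y-1)^2}Y(a,y)b$, and the product is $\Res_y\frac{e^y}{e^y-1}Y(a,y)b$. Taking $b=\1$ shows $L(-1)V\subseteq O$. So multiplication by $\omega$ on $V/O$ is induced by
$$\Lambda v=\Res_y\tfrac12\coth(y/2)Y(\omega,y)v.$$
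By assumption there is a monic polynomial $P$, of degree $d\ge1$, with $P(\Lambda)\1\in O$.

Put $\lambda=\pi i/t$, $\tilde v=\lambda^{-L(0)}v$ and
$$Z_v(s)=t^{2N}e^{ct/12}S(\tilde v).$$
In particular $Z_{\1}=t^{2N}e^{ct/12}F(t)>0$. Let $g(y)$ be $e^y/(e^y-1)^2$ or $\frac12\coth(y/2)$, and let $a,b$ be homogeneous. The function $g(y)S(\tilde a,\tilde b;y/\lambda)$ has period $2\pi i$, and its poles with $|\re y|\le s/2$ lie in $2\pi i\bZ$. Hence
\begin{equation}\label{res}
S\big(\lambda^{-L(0)}\Res_y g(y)Y(a,y)b\big)=\frac1{2\pi i}\Big(\int_{s/2}^{s/2+2\pi i}-\int_{-s/2}^{-s/2+2\pi i}\Big)g(y)S(\tilde a,\tilde b;y/\lambda)\,dy.
\end{equation}
On these paths $\im(y/\lambda)=\mp\pi/2$, so Lemma \ref{elliptic}(2) applies; note that $|\lambda|\ge1$. There the first choice of $g$ is $O(e^{-s/2})$ and the second is $\pm\frac12+O(e^{-s/2})$. So, for fixed $u\in O$ and $v\in V$,
\begin{equation}\label{small}
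|S(\tilde u)|\le C\CE^ke^{-s/2}F,\qquad\Big|S(\widetilde{\Lambda v})+\frac{J_++J_-}{4s}\Big|\le C\CE^ke^{-s/2}F,
\end{equation}
where $G(x)=S(\omega,\tilde v;x)$ and $J_\pm=\int_0^{2t}G(r\pm\pi i/2)\,dr$.

To find $J_++J_-$, we integrate $\frac1{2\pi}G(r+i\theta)$ over the torus in both orders. Integrating first over $r$ gives $\frac12(J_++J_-)$ by Cauchy's theorem. Integrating first over $\theta$ replaces $A$ by $L(0)-c/24$ in the first three traces in the proof of Lemma \ref{elliptic}. Since $\partial_t\xi=-\frac12(L(0)\xi+\xi L(0))$, the subsequent integral over $r$ gives $-t(\partial_tS)(\tilde v)-\frac{ct}{12}S(\tilde v)$, where the argument of $S$ is not differentiated.

By Fubini's theorem, the difference of the two results comes from the polar terms of order at least two on small squares centered at the poles. For $(r+i\theta)^{-2}$, the iterated integral over such a square is $\pi$ if $\theta$ is integrated first and $-\pi$ otherwise. For $(r+i\theta)^{-j}$ with $j\ge3$ the two agree, because $x^{-j}$ has a single-valued second primitive. So the difference is the sum of the Laurent coefficients of $G$ of order $-2$, that is,
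$$-t(\partial_tS)(\tilde v)-\frac{ct}{12}S(\tilde v)=\frac{J_++J_-}{2}+2NS(\tilde v)+S(L(0)\tilde v).$$
As $t\partial_t\tilde v=L(0)\tilde v$ and $s\partial_s=-t\partial_t$, this says $sZ_v'=\frac12t^{2N}e^{ct/12}(J_++J_-)$. Hence (\ref{small}) becomes
\begin{equation}\label{ode}
|Z_u|\le C\CE^ke^{-s/2}Z_{\1},\qquad|Z_v'+2Z_{\Lambda v}|\le C\CE^ke^{-s/2}Z_{\1}.
\end{equation}

We use (\ref{ode}) for $u=P(\Lambda)\1$ and $v=\Lambda^j\1$ with $0\le j<d$. On $[s_0,s_0+2]$ we have $\CE\le e^{s_0/C_0}+s_0$. So, if $C_0$ is large enough, the vector ${\bf Z}=(Z_{\Lambda^j\1})_{0\le j<d}$ satisfies
$$|{\bf Z}'-{\bf A}{\bf Z}|\le Z_{\1}\qquad\mbox{on }[s_0,s_0+2],$$
where $-\frac12{\bf A}$ is the companion matrix of $P$. If the first coordinate of $e^{\sigma{\bf A}}{\bf x}$ vanishes for $0\le\sigma\le1$, then ${\bf x}=0$ by differentiation. So its maximum modulus on $[0,1]$ is a norm in ${\bf x}$, and variation of constants gives $|{\bf Z}(s_0)|\le C\max_{[s_0,s_0+1]}Z_{\1}$. Since $|{\bf Z}'|\le C|{\bf Z}|$, we obtain
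$$Z_{\1}(s_0+2)\le C_1\max_{[s_0,s_0+1]}Z_{\1},$$
where $C_1\ge1$ depends only on $P$. By the mean value theorem, $(\log Z_{\1})'\le\log C_1$ at some point of $[s_0,s_0+2]$. Finally
$$(\log Z_{\1})'=\frac{\pi^2}{s^2}\Big(\hat E(s)-\frac{2Ns}{\pi^2}-\frac c{12}\Big),$$
and the lemma follows after enlarging $C_0$.
\prend

We can now prove Proposition \ref{key}. Put $\sigma=N^{1/4}$. Assume that $N$ is so large that $\sigma\ge C_0$ and
$$(4s)^6\le e^{s/C_0},\qquad s^4(s+2)+C_0(s+2)^2\le s^6\qquad\mbox{for all }s\ge\sigma.$$
If $s_0\ge\sigma$ and $\hat E(4s_0)\le(4s_0)^6$, then Lemma \ref{upper} applies. Since $\hat E$ is non-decreasing and $N\le s_0^4$, it gives $\hat E(s_0)\le s_0^6$. By (\ref{apriori}), the inequality $\hat E(s)\le s^6$ holds at $s=4^j\sigma$ for large $j$. By descending induction it holds for all $j\ge0$. Hence Lemma \ref{upper} applies with $s_0=\sigma$. Comparing it with Lemma \ref{lower}, we get
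$$\frac N{12}\le\Big(C_0+\frac{c}{12\pi^2}\Big)(N^{1/4}+2)^2.$$
So $N$ is bounded, and Proposition \ref{key} is proved.

\medskip

We turn to Theorem \ref{Uni}. The implication (a)$\Rightarrow$(b) is in \cite{DLM2}, and (b)$\Rightarrow$(c) follows from Zhu's correspondence between simple modules of $V$ and of $A(V)$. Lemma \ref{alg} gives (c)$\Rightarrow$(d).

Assume (d), and let $R$ be the graded commutative algebra $V/C_2(V)$. The VOA $V\otimes V$ is simple and unitary. In its Zhu algebra, the conformal vector is the sum of two commuting homomorphic images of $[\omega]$, and so it is algebraic. Also $(V\otimes V)/C_2(V\otimes V)=R\otimes R$. We apply Proposition \ref{key} to $V$ and $V\otimes V$. By the graded Nakayama lemma, $R$ and $R\otimes R$ are finitely generated graded modules over a polynomial ring in one variable, which acts by $\omega$ and by $\omega\otimes1+1\otimes\omega$, respectively. In particular, the homogeneous parts of $R\otimes R$ have bounded dimension. If $\dim R=\infty$, then $\omega$ is not nilpotent in $R$. The $n+1$ elements $\omega^j\otimes\omega^{n-j}$ of weight $2n$ are then linearly independent for every $n$, a contradiction. Thus (a) holds.

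A rational VOA satisfies (b) by \cite{DLM1}, and a rational $C_2$-cofinite VOA of CFT-type is regular by \cite[Theorem 4.5]{ABD}. This proves Theorem \ref{Uni}.

\section{Proof of Theorem \ref{Hol}}
In this section $V$ is any simple holomorphic VOA, and $n_0\le0$ is its lowest weight. Recall from \cite{L1} that if $e$ lies in a weak module and $L(-1)e=0$, then $v\mapsto v(-1)e$ is a homomorphism of $V$-modules. In particular, the kernel of $L(-1)$ on $V$ is $\bC\1$ by Schur's lemma.

\begin{lmm}\label{quot}
Every nonzero finitely generated submodule of an $\bN$-gradable $V$-module has a quotient isomorphic to $V$.
\end{lmm}

\pr
By Zorn's lemma it has a simple quotient $U$. The grading induces an exhaustive filtration $0=U^{-1}\subseteq U^0\subseteq U^1\subseteq\cdots$ with $o_k(v)U^n\subseteq U^{n-k}$. The first nonzero term is an $A(V)$-module, so by Lemma \ref{alg} it contains an eigenvector $x$ of $L(0)$. Then $U$ is spanned by the vectors $o_{-k}(v)x$ with $k\ge0$. Hence $U$ is $\bN$-gradable, and $U\cong V$.
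\prend

As in \cite{M1}, we study a self-extension of $V$ through the vector $L(-1)e$, where $e$ lifts the vacuum. In place of unitarity we use Li's $\Delta$-operator \cite{L2}.

\begin{prop}\label{ext}
Every exact sequence $0\to V\to M\to V\to0$ of weak $V$-modules splits.
\end{prop}

\pr
Let $e\in M$ map to $\1$, and put $u=L(-1)e$, which lies in the submodule $V$. It suffices to show $u\in L(-1)V$, since $e$ can then be corrected so that $L(-1)e=0$. We have $(L(0)-1)u=L(-1)L(0)e\in L(-1)V$. So after changing $e$ we may assume $u\in V_1$. For $v\in V$, skew symmetry gives a telescoping sum
$$u(0)v=\sum_{j\ge0}\frac{(-1)^{j+1}}{j!}L(-1)^j\big(L(-1)v(j)e+jv(j-1)e\big)=0.$$

Put $D(z)=\sum_{n\ge1}\frac{(-1)^{n-1}}{n}u(n)z^{-n}$. Since $u(0)=0$ on $V$, the commutator formula gives
$$D(z)\1=0,\quad[L(-1),D(z)]=-D'(z),\quad[D(z),Y(v,x)]=Y(D(z+x)v,x).$$
As $D(z)$ lowers weights, $\Delta(z)=e^{\lambda D(z)}$ maps $V$ to $V[z^{-1}]$ for each $\lambda\in\bC$, and
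$$\Delta(z)\1=\1,\quad[L(-1),\Delta(z)]=-\Delta'(z),\quad\Delta(z)Y(v,x)=Y(\Delta(z+x)v,x)\Delta(z).$$
By \cite[\S 2]{L2}, these three identities imply that $Y^\lambda(v,z)=Y(\Delta(z)v,z)$ defines a weak $V$-module $V^\lambda$ on the space $V$. Since $u(n)$ lowers weights by $n$, the original grading makes $V^\lambda$ an $\bN$-gradable module. Denote its Virasoro operators by $L^\lambda(n)$.

Let $U\subseteq V^\lambda$ be generated by an eigenvector of $L^\lambda(0)$ in $V_{n_0}$. Then $U$ is graded, and $L^\lambda(0)-L(0)$ is a scalar on $U$. By Lemma \ref{quot} there is a surjection $U\to V$. It does not kill the generator, so the scalar is zero and $U\cap V_n$ maps onto $V_n$. Counting dimensions, we find $V^\lambda=U\cong V$, and the isomorphism preserves the grading.

Therefore $L^\lambda(-1):V_0\to V_1$ has a nonzero kernel for every $\lambda$. Since this map is polynomial in $\lambda$, there is a polynomial $x(\lambda)\in V_0[\lambda]$ with $L^\lambda(-1)x(\lambda)=0$ and $x(0)\ne0$. We may assume $x(0)=\1$. Differentiating at $\lambda=0$ and using skew symmetry, we get
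$$-L(-1)x'(0)=\Res_zY(D(z)\omega,z)\1\equiv u(1)\omega\equiv L(0)u=u\pmod{L(-1)V}.$$
Hence $u\in L(-1)V$.
\prend

To prove (1) of Theorem \ref{Hol}, it is enough to show that the submodule $M$ generated by one vector $m$ of an $\bN$-gradable module is a sum of copies of $V$. There is $n$ such that $o_k(v)m=0$ for all $v\in V$ and $k>n$. Since $V$ is simple, the vectors of $V$ with this property have weights at most $n+n_0$. So $d=\dim\Hom_V(M,V)$ is finite, and a basis of this space gives a surjection $\varphi:M\to V^{\oplus d}$. Let $K$ be its kernel.

Write $\varphi(m)=(v^1,\dots,v^d)$, and let $e_i\in M$ lift the vacuum of the $i$-th summand. Let $K_0\subseteq K$ be the submodule generated by $m-\sum_iv^i(-1)e_i$ and the vectors $L(-1)e_i$. The $e_i$ define a surjection $V^{\oplus d}\to M/K_0$ whose composite with $\varphi$ is the identity. So $K=K_0$ is finitely generated. If $K\ne0$, then Lemma \ref{quot} gives a submodule $K'$ with $K/K'\cong V$. By Proposition \ref{ext}, $K/K'$ is a direct summand of $M/K'$. We then have a homomorphism $M\to V$ which does not vanish on $K$, contrary to the definition of $K$. Hence $M\cong V^{\oplus d}$, which proves (1).

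Part (2) follows from (1) and Theorem \ref{Uni}. This proves Theorem \ref{Hol}.

\begin{thebibliography}{CKLW}
\bibitem[ABD]{ABD} T.~Abe, G.~Buhl and C.~Dong, Rationality, regularity, and $C_2$-cofiniteness, Trans. Amer. Math. Soc. {\bf 356} (2004).
\bibitem[CKLW]{CKLW} S.~Carpi, Y.~Kawahigashi, R.~Longo and M.~Weiner, From vertex operator algebras to conformal nets and back, Mem. Amer. Math. Soc. {\bf 254} (2018).
\bibitem[CT]{CT} S.~Carpi and L.~Tomassini, Energy bounds for vertex operator algebra extensions, Lett. Math. Phys. {\bf 113} (2023).
\bibitem[DJX]{DJX} C.~Dong, X.~Jiao and F.~Xu, On the Haagerup vertex operator algebras, arXiv:2611.04778.
\bibitem[DLM1]{DLM1} C.~Dong, H.~Li and G.~Mason, Twisted representations of vertex operator algebras, Math. Ann. {\bf 310} (1998).
\bibitem[DLM2]{DLM2} C.~Dong, H.~Li and G.~Mason, Modular-invariance of trace functions in orbifold theory and generalized moonshine, Comm. Math. Phys. {\bf 214} (2000).
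\bibitem[DL]{DL} C.~Dong and X.~Lin, Unitary vertex operator algebras, J. Algebra {\bf 397} (2014).
\bibitem[DM]{DM} C.~Dong and G.~Mason, Holomorphic vertex operator algebras of small central charge, Pacific J. Math. {\bf 213} (2004).
\bibitem[EMS]{EMS} J.~van Ekeren, S.~M\"oller and N.~R.~Scheithauer, Construction and classification of holomorphic vertex operator algebras, J. Reine Angew. Math. {\bf 759} (2020).
\bibitem[FH]{FH} C.~J.~Fewster and S.~Hollands, Quantum energy inequalities in two-dimensional conformal field theory, Rev. Math. Phys. {\bf 17} (2005).
\bibitem[GW]{GW} R.~Goodman and N.~R.~Wallach, Projective unitary positive-energy representations of ${\rm Diff}(S^1)$, J. Funct. Anal. {\bf 63} (1985).
\bibitem[HT1]{HT1} A.~G.~Henriques and J.~E.~Tener, Integrating positive energy representations of the Virasoro algebra, arXiv:2506.08684.
\bibitem[HT2]{HT2} A.~G.~Henriques and J.~E.~Tener, A genus zero functorial CFT associated to the vacuum sector of a conformal net, arXiv:2608.24437.
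\bibitem[I]{I} Integrable VOAs, preprint, arXiv:2612.14770.
\bibitem[LL]{LL} J.~Lepowsky and H.~Li, {\it Introduction to Vertex Operator Algebras and Their Representations}, Progr. Math. {\bf 227}, Birkh\"auser, 2004.
\bibitem[L1]{L1} H.~Li, Symmetric invariant bilinear forms on vertex operator algebras, J. Pure Appl. Algebra {\bf 96} (1994).
\bibitem[L2]{L2} H.~Li, The physics superselection principle in vertex operator algebra theory, J. Algebra {\bf 196} (1997).
\bibitem[M1]{M1} M.~Miyamoto, Rationality of holomorphic vertex operator algebras, arXiv:2303.12268.
\bibitem[M2]{M2} M.~Miyamoto, Borcherds's Lie algebra and $C_2$-cofiniteness of vertex operator algebras of moonshine type, arXiv:2312.02427.
\bibitem[O]{O} OpenAI, Strongly rational unitary vertex operator algebras and conformal nets, preprint (2026), github.com/openai/math.
\bibitem[SY]{SY} J.~Sun and R.~Yang, Classification and $C_2$-cofiniteness of rational vertex operator algebras generated in low conformal weights, arXiv:2611.06983.
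\bibitem[Z]{Z} Y.~Zhu, Modular invariance of characters of vertex operator algebras, J. Amer. Math. Soc. {\bf 9} (1996).
\end{thebibliography}

\end{document}
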